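\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Total Q-Curvature without Conformal Flatness]{A Sharp Bound of the Total Q-Curvature and the Isoperimetric Deficit for Complete Four-manifolds without Conformal Flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend the theorems of Cohn-Vossen, Huber and Finn to complete four-manifolds whose scalar curvature is nonnegative near infinity and whose Q-curvature has integrable negative part. Neither conformal flatness nor any topological condition is assumed. If the scalar curvature is nonnegative everywhere, the total Q-curvature is at most $(2-k)Y^2/48$, where $k$ is the number of ends and $Y$ is the Yamabe constant. If the Yamabe constant is positive near infinity and the Weyl tensor is square integrable, the manifold has finite topological type, its ends are cylinders over spherical space forms, and its Gauss-Bonnet-Chern deficit is a weighted sum of isoperimetric ratios.
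\end{abstract}
\maketitle

\section{Introduction}

We first fix the notation. Throughout, $(M,g)$ is a smooth, connected, complete and noncompact Riemannian four-manifold without boundary, and $k\in\{1,2,\dots,\infty\}$ is the number of its ends. We write $\Delta=\dv\nabla$, denote the volume and area elements by $dV_g$ and $d\sigma_g$, and use $\lesssim$ for an inequality up to a constant factor. Let $R$, $\Ric$ and $W$ be the scalar, Ricci and Weyl curvatures, with $|W|^2=W_{ijkl}W^{ijkl}$. The Schouten tensor $A$, its trace $J$ and the Q-curvature are
$$
J=\frac R6,\qquad A=\frac12(\Ric-Jg),\qquad Q=-\Delta J-2|A|^2+2J^2 .
$$
For $g=e^{2u}|dx|^2$ this gives $Q_g=e^{-4u}\Delta^2u$. The Yamabe constant of an open set $\Omega\subset M$ is the conformal invariant
$$
Y(\Omega)=\inf_{0\ne\psi\in C_c^\infty(\Omega)}\frac{\int(6|\nabla\psi|^2+R\psi^2)\,dV_g}{\big(\int\psi^4\,dV_g\big)^{1/2}}\le Y(\mathbb S^4)=\sqrt{384}\,\pi .
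$$

The model for the theory of total Q-curvature is a group of three theorems on a complete surface $N$ whose Gaussian curvature $K_N$ has integrable negative part. By Huber \cite{Hu}, $N$ has finite topological type and $K_N$ is integrable. By Cohn-Vossen \cite{CV}, the deficit $\chi(N)-\frac1{2\pi}\int_NK_N$ is nonnegative. By Finn \cite{Fi}, it equals the sum of the asymptotic isoperimetric ratios of the ends.

In 2000, Chang, Qing and Yang \cite{CQY1} treated a complete metric $g=e^{2u}|dx|^2$ on $\mathbb R^4$ with $R_g\ge0$ outside a compact set and $Q_g$ integrable. They proved
\begin{equation}\label{cqy1}
\int_{\mathbb R^4}Q_g\,dV_g\le8\pi^2
\end{equation}
and
\begin{equation}\label{cqy2}
1-\frac1{8\pi^2}\int_{\mathbb R^4}Q_g\,dV_g=\lim_{r\to\infty}\frac{\area_g(\partial B_r)^{4/3}}{4(2\pi^2)^{1/3}\vol_g(B_r)} .
\end{equation}
Fang \cite{Fa} carried (\ref{cqy1}) to even dimensions, and Ndiaye and Xiao \cite{NX} carried both statements to every $\mathbb R^n$, $n\ge3$. Manifolds with finitely many ends, each conformal to the exterior of a Euclidean ball, are covered in \cite{CQY2,Fa,BN}.

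Analogues of Huber's theorem have been found for metrics conformal to a domain in a given smooth manifold; see \cite{CQY2,CH,CL,LW}. The closest one is due to Ma and Qing \cite{MQ}: in dimension four, $R_g\ge0$ and $Q_g^-\in L^1$ force the removed set to be finite. As Laurain and Martino \cite{LM} stress, such results presuppose a compactification. Their own removable singularity theorem starts from an end of known topology and needs a bound on the Bach tensor. On closed four-manifolds with $Y\ge 0$, Gursky \cite{Gu} bounded the total Q-curvature by $Y^2/24\le16\pi^2$. Very recently, in a study of open four-manifolds under sign conditions on the curvatures, M. Li \cite{Li} obtained a Cohn-Vossen type inequality and deduced that the fundamental group is finite when $Q_g\not\equiv0$.

In this paper we obtain four-dimensional forms of all three classical theorems. The Q-curvature may change sign, and nothing is assumed about the topology or about a compactification.

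\begin{theorem}\label{t1}
Let $(M,g)$ satisfy
\begin{equation}\label{hyp}
R_g\ge0\ \hbox{ outside a compact set}\quad\hbox{and}\quad\int_MQ_g^-\,dV_g<\infty .
\end{equation}
Then $\int_M|Q_g|\,dV_g<\infty$, and the following hold.

{\rm(a)} If $R_g\ge0$ on $M$, then
\begin{equation}\label{main1}
\int_MQ_g\,dV_g\le(2-k)\frac{Y(M)^2}{48}\le8\pi^2,
\end{equation}
where the middle term is read as $0$ when $Y(M)=0$.

{\rm(b)} If $Y(M\setminus K)>0$ for some compact set $K$, then $k<\infty$. If in addition $\int_M|W_g|^2dV_g<\infty$, then $M$ is diffeomorphic to the interior of a compact manifold bounded by spherical space forms $\mathbb S^3/\Gamma_1,\dots,\mathbb S^3/\Gamma_k$, and
\begin{equation}\label{main2}
\chi(M)-\frac1{32\pi^2}\int_M\big(|W_g|^2+4Q_g\big)\,dV_g=\sum_{i=1}^k\frac{\mu_i}{|\Gamma_i|^{2/3}}\ge0 .
\end{equation}
Here
$$
\mu_i=\lim_{t\to\infty}\frac{\area_g(\{s_i=t\})^{4/3}}{4(2\pi^2)^{1/3}\vol_g(\{s_i\le t\})}\in\big[0,|\Gamma_i|^{-1/3}\big],
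$$
and $s_i$ is a proper function on the $i$-th end, without critical points near infinity, such that $e^{2s_i}$ is a quotient of two positive solutions of $6\Delta_g\phi=R_g\phi$.
\end{theorem}

Two remarks explain the scope of the theorem. The first concerns sharpness. On $\mathbb S^4\setminus\{p_1,\dots,p_k\}\subset\mathbb R^5$, the metric $\big(\sum_i|x-p_i|^{-1}\big)^2g_{\mathbb S^4}$ is complete, has positive scalar curvature, and has total Q-curvature $8\pi^2(2-k)$. So the first inequality in (\ref{main1}) is attained for every finite $k$. It also shows that $R_g\ge0$ and $\int Q_g\,dV_g>0$ force $k=1$ and $Y(M)>0$.

The second concerns the hypotheses. The two conditions in (b) are conformally invariant, and they hold whenever $M$ is conformal to a domain in a closed manifold or orbifold. The condition on $W_g$ is needed for the integral in (\ref{main2}) to be finite. Hyperbolic space, where $Q=6$, shows that the condition on $R_g$ cannot be dropped. Nor can the Yamabe condition. To see this, lift a metric of positive scalar curvature on $(\mathbb S^1\times\mathbb S^2)\#(\mathbb S^1\times\mathbb S^2)$ to an infinite cyclic cover $N$, and let $\rho$ be a smoothed distance function on $N$ with bounded derivatives. For small $\epsilon>0$ the metric $g_N+e^{-2\epsilon\rho}d\theta^2$ on $N\times\mathbb S^1$ has $R>0$, finite volume, and bounded $Q$ and $W$, while its topological type is infinite. Finally, (b) fails in dimension six: $\mathbb S^3\times\mathbb H^3$ has vanishing scalar curvature and vanishing critical Q-curvature, and is conformal to $\mathbb S^6\setminus\mathbb S^2$.

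The proof occupies the next four sections. Since no kernel representation or radial symmetrization is available, we work in conformal metrics built from $g$ itself. Section 2 passes to a metric that is scalar-flat near infinity and defines a mass at infinity. Section 3 shows that completeness puts a sharp minimal mass on each end. Section 4 constructs $s_i$ and excludes its critical points by an induction over the dyadic values of $|ds_i|$. Section 5 converts the mass into an isoperimetric ratio.

Several ideas are borrowed. We read the Q-curvature equation as a second order equation for $-\Delta u$, as in \cite{MQ}, and use the truncations of \cite{BB}. The mass bound is modelled on the Brezis-Merle inequality \cite{BM}, and the use of almost minimizers of the Yamabe quotient follows \cite{Gu}. The Green function identities of Section 4 are related to those in \cite{Co,HY}. The persistence of nondegeneracy of harmonic functions across scales is known from \cite{CN}, under pointwise Ricci bounds and by a different argument.

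\section{Proof of (\ref{main1}) -- Mass at Infinity}

In this section we assume only (\ref{hyp}). Fix a nonempty compact smooth domain $K$ with $J_g\ge0$ on $E=\overline{M\setminus K}$, and a smooth exhaustion $\Omega_j\supset K$ of $M$. Call a positive $\phi\in C^\infty(M)$ \emph{admissible} if $\phi|_E$ is the increasing limit of the solutions of
$$
\Delta_g\phi_j=J_g\phi_j\ \hbox{ in }\Omega_j\setminus K,\qquad\phi_j=\phi\ \hbox{ on }\partial K,\qquad\phi_j=0\ \hbox{ on }\partial\Omega_j .
$$
By the maximum principle, admissible functions exist and are bounded. Put
$$
h=\phi^2g,\qquad u=-\log\phi .
$$
In Sections 2 and 3 all unmarked norms, operators, curvatures and integrals refer to $h$. Thus $J=0$ on $E$. The functions $\eta_j=\phi_j/\phi$, extended by $1$ on $K$ and by $0$ off $\Omega_j$, increase to $1$ and are harmonic in $\Omega_j\setminus K$. Their energy equals their flux through $\partial K$, so
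\begin{equation}\label{par}
\int|\nabla\eta_j|^2\to0 .
\end{equation}
The letter $\zeta$ denotes a smooth function with $0\le\zeta\le1$ which vanishes near $K$ and equals $1$ outside a compact set. We write $A^\circ$ for the trace-free part of $A$.

\begin{proposition}\label{p2}
Let $\phi$ be admissible. If
$$
v=J-\Delta u,\qquad X=4A^\circ\nabla u-J\nabla u,\qquad f=e^{4u}Q_g+2|A^\circ|^2-\tfrac32J^2,
$$
then:

{\rm(i)} $v\ge|\nabla u|^2$ on $E$, and
\begin{equation}\label{eq}
-\dv(\nabla v-X)=f .
\end{equation}

{\rm(ii)} $\int|Q_g|\,dV_g$, $\int|A|^2$ and $\sup_t\int_{\{t<u<t+1\}}|\nabla u|^4$ are finite.

{\rm(iii)} If $\alpha:M\to[0,1]$ is locally Lipschitz and $(|\nabla v|+|X|)|\nabla\alpha|\in L^1$, then
$$
m(\alpha):=\int\big(\langle\nabla v-X,\nabla\alpha\rangle-\alpha f\big)=\lim_{t\to\infty}\frac1t\int_{\{v<t\}}\alpha|\nabla v|^2 .
$$
In particular $m$ is nonnegative and additive, it vanishes on functions of compact support, and
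\begin{equation}\label{total}
\int Q_g\,dV_g=\int\big(\tfrac32J^2-2|A^\circ|^2\big)-m(1).
\end{equation}
\end{proposition}

\begin{proof}
(i) For any two metrics $g=e^{2u}h$, the conformal transformation laws read
$$
e^{2u}J_g=J-\Delta u-|\nabla u|^2,\qquad e^{4u}Q_g=Q+\Delta^2u+\dv\big(4A\nabla u-2J\nabla u\big).
$$
Both assertions follow, since $Q=-\Delta J-2|A^\circ|^2+\frac32J^2$.

(ii) The volume growth of $g$ is unknown, so we first make $\phi$ integrable. For $0<\delta\le1$ construct $\phi_\delta$ on $E$ like $\phi$, with $J_g+\delta$ in place of $J_g$ and the same values on $\partial K$. Exchanging two monotone limits shows that $\phi_\delta\uparrow\phi$ as $\delta\downarrow0$, and the convergence is locally smooth. Integrating the equations of the Dirichlet approximations gives $\delta\int_E\phi_\delta\,dV_g\lesssim1$.

Until we let $\delta\to0$, the symbols $h,u,v,X,f$ refer to $\phi_\delta$. Part (i) remains true, and $J=-\delta\phi_\delta^{-2}$. For $\tau>0$ set $F=(1+\tau e^u)^{-1}$ and $z=1-F$. Then $F\le\phi_\delta/\tau$, $\inf z>0$, $\nabla F=-Fz\nabla u$, and
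\begin{equation}\label{lapF}
\Delta F=Fz\big((2z-1)|\nabla u|^2+v-J\big)\ge Fz^2(v+|\nabla u|^2).
\end{equation}
Fix $o\in M$ and let $\eta=\min\{1,(2-d_g(o,\cdot)/r)_+\}$, which has compact support by completeness. We have
\begin{equation}\label{small}
\int_EFJ^2\lesssim\frac\delta\tau,\qquad\lim_{r\to\infty}\int_EF\big(|\nabla\eta|^2+|\nabla\eta|^4\big)=0 .
\end{equation}

Let $0<\epsilon\le1/128$, $\theta=(1+v)^{-\epsilon}$ and $\Theta=\int_0^v(1+t)^{-\epsilon}dt$, so that $v\theta\le\Theta\le2v\theta$. We test (\ref{eq}) with $\xi=\zeta\eta^4F\theta$. Write $\theta\nabla v=\nabla\Theta$, integrate by parts and use (\ref{lapF}) to get
$$
\int\zeta\eta^4\theta\langle\nabla v,\nabla F\rangle\le-\int\xi z^2v(v+|\nabla u|^2)+2\int F\theta v^{3/2}|\nabla(\zeta\eta^4)| .
$$
Since $|A^\circ(e,e)|\le\frac{\sqrt3}2|A^\circ|$ for unit vectors $e$,
$$
-\langle X,\nabla F\rangle\le F\big(\sqrt3|A^\circ|^2+\sqrt3z^2|\nabla u|^4+\tfrac18z^2v^2+2J^2\big).
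$$
Since $|X|^2\le32(|A^\circ|^2+J^2)v$,
$$
\langle\nabla v-X,\nabla\theta\rangle\le-\frac{\epsilon\theta|\nabla v|^2}{2(1+v)}+16\epsilon\theta(|A^\circ|^2+J^2).
$$
Also $v(v+|\nabla u|^2)-\sqrt3|\nabla u|^4\ge(2-\sqrt3)v^2$, and $2-\sqrt3>1/4$. Adding up, we find
\begin{align*}
&\int\xi\Big(e^{4u}Q_g+\frac{|A^\circ|^2+z^2v^2}8+\frac{\epsilon|\nabla v|^2}{2(1+v)}\Big)\\
&\qquad\le4\int_EFJ^2+2\int F\theta\big(|\nabla v|+|X|+v^{3/2}\big)|\nabla(\zeta\eta^4)| .
\end{align*}
The part of the last integral containing $\nabla\zeta$ lives on a fixed compact set, and is bounded independently of $r,\epsilon,\delta,\tau$. By Young's inequality and $\inf z>0$, the part containing $\nabla\eta$ is at most
$$
\int\xi\Big(\frac{|A^\circ|^2+J^2+z^2v^2}{16}+\frac{\epsilon|\nabla v|^2}{2(1+v)}\Big)+C_{\epsilon,\tau}\int_EF\big(|\nabla\eta|^2+|\nabla\eta|^4\big).
$$
Now let $r\to\infty$, $\epsilon\to0$ and $\delta\to0$, in this order. By (\ref{hyp}), (\ref{small}) and Fatou's lemma, the original metric $h$ satisfies
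$$
\int\zeta F\big(e^{4u}Q_g^++|A|^2+z^2v^2\big)\lesssim1\quad\hbox{uniformly in }\tau .
$$
Letting $\tau\to0$ gives the first two assertions, and taking $\tau=e^{-t}$ gives the third.

(iii) By (ii), $f\in L^1$. On $E$ we have $|X|\le4|A|\sqrt v$, so dominated convergence gives $\int_{\{v<t\}}|X|^2=o(t)$. Testing (\ref{eq}) with $\eta_j^2(t-v)_+$ and using (\ref{par}), we get $\int_{\{v<t\}}|\nabla v|^2\lesssim t$ for $t\ge1$. We may therefore test with $\eta_j\alpha(1-v/t)_+$ and let $j\to\infty$. The result is
$$
\frac1t\int_{\{v<t\}}\alpha\langle\nabla v-X,\nabla v\rangle=\int\Big(1-\frac vt\Big)_+\big(\langle\nabla v-X,\nabla\alpha\rangle-\alpha f\big).
$$
It remains to let $t\to\infty$.
\end{proof}

\section{Proof of (\ref{main1}) -- Mass of an End}

In this section we bound the mass of each end from below in terms of $S=Y(M\setminus K)/6$. By a \emph{cutoff} we mean a locally Lipschitz function $\alpha:M\to[0,1]$ which vanishes on $K$ and has $\nabla\alpha\in L^5$.

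\begin{proposition}\label{p3}
Let (\ref{hyp}) hold. In {\rm(i)--(iv)}, let $\phi$ be admissible and $S>0$. Then:

{\rm(i)} $\vol(M)<\infty$, $\vol\{v>t\}\lesssim t^{-2}$ and $\vol\{|\nabla v|>t\}\lesssim t^{-4/3}$. The mass $m(\alpha)$ is defined for every cutoff. There are compactly supported Lipschitz functions $0\le\rho_j\le1$, equal to $1$ on any given compact set for large $j$, with $\sup_j\|\nabla\rho_j\|_4<\infty$.

{\rm(ii)} If $\alpha$ is a cutoff and $\alpha e^u\in L^p$ for some $p>4$, then $\{\alpha=1\}$ is compact.

{\rm(iii)} If $\alpha$ is a cutoff and $\Lambda>8m(\alpha)/(3S^2)$, there is a compact set $K'$ such that
$$
\int v\psi^2\le\Lambda\int|\nabla\psi|^2
$$
for all bounded locally Lipschitz $\psi$ supported in $\{\alpha=1\}\setminus K'$.

{\rm(iv)} If $\alpha,\alpha_0$ are cutoffs, $\alpha=1$ on the support of $\alpha_0$, and $\{\alpha_0=1\}$ is not compact, then $m(\alpha)\ge3S^2/4$. Consequently $3kS^2/4\le m(1)<\infty$.

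{\rm(v)} (\ref{main1}) holds when $R_g\ge0$ on $M$.
\end{proposition}

\begin{proof}
(i) Conformal invariance, (\ref{par}) and truncation give
\begin{equation}\label{sob}
S\|\psi\|_4^2\le\int|\nabla\psi|^2
\end{equation}
for every locally Lipschitz $\psi$ vanishing on $K$. The choice $\psi=\zeta$ shows that the volume is finite. The choice $\psi=(\min\{v,t\}-t/2)_+$ with $t$ large bounds $\vol\{v>t\}$. Then
$$
\vol\{|\nabla v|>t\}\le\vol\{v\ge t^{2/3}\}+t^{-2}\int_{\{v<t^{2/3}\}}|\nabla v|^2\lesssim t^{-4/3}.
$$
Hence $\nabla v,X\in L^{5/4}$, and $m(\alpha)$ is defined. Finally take
$$
\rho_j=\min\{1,(j+1-u)_+\}\cdot\min\{1,(2-d_g(o,\cdot)/r_j)_+\}
$$
with $r_j\to\infty$ fast. The gradient bound follows from Proposition \ref{p2} (ii) and $\vol_g\{u<j+1\}<\infty$.

(ii) We may assume $p\le5$. If $\psi\ge0$ is Lipschitz, has compact support and vanishes on $K$, then (\ref{sob}) gives
$$
S(t'-t)^2\vol\{\psi>t'\}^{1/2}\le\|\nabla\psi\|_p^2\vol\{\psi>t\}^{1-2/p}\qquad(0\le t<t').
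$$
As $1-2/p>1/2$, Stampacchia's iteration yields $\sup\psi\lesssim\|\nabla\psi\|_p$. Suppose $\alpha(x)=1$ and take $\psi=\alpha\,(1-d_g(x,\cdot))_+$, whose support is compact by completeness. Since $|\nabla d_g(x,\cdot)|\le e^u$, we get
$$
1\lesssim\int_{\{d_g(x,\cdot)<1\}}\big(|\nabla\alpha|+\alpha e^u\big)^p .
$$
The right side tends to $0$ as $x\to\infty$.

(iii) Fix a small $\epsilon>0$. Choose $\zeta$ supported so far out that $\varrho=\zeta(|f|+16|A|^2/\epsilon)$ has integral at most $\epsilon$. The solutions of $-\Delta w=\varrho$ on $\Omega_j\setminus K$ with zero boundary values satisfy $\int_{\{w<t\}}|\nabla w|^2\le\epsilon t$. As in (i), they are bounded in $L^{5/3}$. So they increase to a solution $w$ on $E$ with the same bounds. Set $V=1+v+w$. Then $V\in L^{5/3}(E)$,
\begin{equation}\label{enV}
\limsup_{t\to\infty}\frac1t\int_{\{V<t\}}\alpha^2|\nabla V|^2\le\big(\sqrt{m(\alpha)}+\sqrt\epsilon\big)^2,
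\end{equation}
and $-\dv(\nabla V-X)\ge|X|^2/(\epsilon V)$ where $\zeta=1$.

Let $\psi$ be Lipschitz with compact support in $\{\alpha=\zeta=1\}$. Put $D=\|\nabla\psi\|_2$, $P=\|\psi\nabla V/V\|_2$ and $N=\|\psi X/V\|_2$. Testing the last inequality with $\psi^2/V$ gives $P^2+N^2/\epsilon\le2PD+N(2D+P)$. Hence $P\le(2+O(\epsilon))D$.

For $\lambda>0$ define
$$
U_\lambda=\frac V{\lambda+V},\qquad b_\lambda=\frac{\sqrt{\lambda V}}{\lambda+V},\qquad\hbox{so that}\quad Vb_\lambda^2=\lambda U_\lambda^2 .
$$
Direct integration gives
$$
\int_0^\infty b_\lambda^2\frac{d\lambda}\lambda=1,\qquad\int_0^\infty b_\lambda^4\frac{d\lambda}\lambda=\frac16,\qquad\int_0^\infty|\nabla b_\lambda|^2\frac{d\lambda}\lambda=\frac{|\nabla V|^2}{12V^2}.
$$
The first identity removes the cross term, and so
\begin{equation}\label{ims}
\int_0^\infty\|\nabla(b_\lambda\psi)\|_2^2\frac{d\lambda}\lambda=D^2+\frac{P^2}{12}\le\Big(\frac43+O(\epsilon)\Big)D^2 .
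\end{equation}
Next, $\lambda U_\lambda^2\le V$, so $\lambda\int U_\lambda^2|\nabla\alpha|^2\to0$ as $\lambda\to\infty$ by dominated convergence. Moreover
$$
\lambda\int\alpha^2|\nabla U_\lambda|^2=\int_0^\infty\frac{4\lambda^3}{(\lambda+t)^5}\Big(\int_{\{V<t\}}\alpha^2|\nabla V|^2\Big)dt,\qquad\int_0^\infty\frac{4\lambda^3t\,dt}{(\lambda+t)^5}=\frac13 .
$$
Let $m_\epsilon=(\sqrt{m(\alpha)}+2\sqrt\epsilon)^2$. By (\ref{enV}) there is $\lambda_0$ with $\lambda\|\nabla(\alpha U_\lambda)\|_2^2\le m_\epsilon/3$ for $\lambda\ge\lambda_0$. For such $\lambda$, two applications of (\ref{sob}) give
$$
\int Vb_\lambda^4\psi^2\le\lambda\|\alpha U_\lambda\|_4^2\|b_\lambda\psi\|_4^2\le\frac{m_\epsilon}{3S^2}\|\nabla(b_\lambda\psi)\|_2^2 .
$$
For $\lambda<\lambda_0$ we use $Vb_\lambda^4\le\lambda$. Integrating against $d\lambda/\lambda$ and using (\ref{ims}), we obtain
$$
\int V\psi^2\le\frac{(8+O(\epsilon))m_\epsilon}{3S^2}D^2+6\lambda_0\int\psi^2 .
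$$
If $\psi$ vanishes on $K'$, then $\int\psi^2\le S^{-1}\vol(M\setminus K')^{1/2}D^2$. Choosing $\epsilon$ small and then $K'$ large proves (iii) for compactly supported $\psi$. The general case follows from (\ref{par}).

(iv) Take $\Lambda$ and $K'$ as in (iii), and change $\alpha_0$ on a compact set so that it vanishes near $K'$. Let $0<p<2/\Lambda$, $n\ge1$, $u_L=\min\{u,L\}$, and
$$
\psi=\alpha_0^ne^{pu_L},\qquad D=\|\nabla\psi\|_2,\qquad\mathcal R=\|e^{pu_L}\nabla(\alpha_0^n)\|_2 .
$$
Since $|\nabla u|^2\le v\in L^1(E)$, (\ref{par}) allows us to test $-\Delta u=v$ with $\psi^2$. Together with (iii) this gives
$$
2p\|\psi\nabla u_L\|_2^2\le\Lambda D^2+2\sqrt\Lambda\,D\mathcal R .
$$
As $D\le p\|\psi\nabla u_L\|_2+\mathcal R$ and $p\Lambda<2$, we conclude that $\|\psi\|_4\lesssim D\lesssim\mathcal R$ uniformly in $L$.

Apply this first to a pair of cutoffs equal to $1$ near infinity. Then $\mathcal R$ is bounded, so $e^{p_0u}\in L^1$ for some $p_0>0$. Now return to the given pair and suppose $m(\alpha)<3S^2/4$. We may then take $\Lambda<2$ and $p>1$. For $n\ge20p/p_0$, H\"older's inequality gives
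$$
\mathcal R\le n\|\nabla\alpha_0\|_5\,\|\psi^{1-1/n}\|_4\,\|e^{pu/n}\|_{20}\lesssim\|\psi\|_4^{1-1/n}.
$$
So $\|\psi\|_4$ stays bounded as $L\to\infty$, and $\alpha_0^ne^u\in L^{4p}$. This contradicts (ii). For the last assertion, put one pair of cutoffs on each unbounded component of the complement of a large compact set, and add the masses.

(v) Let $S_0=Y(M)/6\ge0$. If $J_g\equiv0$ and $S_0=0$, then $Q_g\le0$ and we are done. Otherwise the energy $\int(|\nabla\psi|_g^2+J_g\psi^2)\,dV_g$ controls all local $W^{1,2}$ norms. Let $\mathcal D$ be the completion of $C_c^\infty(M)$ under this energy.

Given $\epsilon>0$, take $\psi_0\in C_c^\infty(M)$ with $\int\psi_0^4\,dV_g=1$ and energy less than $S_0+\epsilon$. Take $\kappa\in C_c^\infty(M)$ with $0\le\kappa\le1$ and $\kappa=1$ on the support of $\psi_0$. For $2<p<4$, minimize the energy in $\mathcal D$ subject to $\int\kappa|\psi|^pdV_g=1$. The constraint is compact and subcritical. So there is a smooth positive minimizer $\phi$, and
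$$
-\Delta_g\phi+J_g\phi=e_p\kappa\phi^{p-1},
$$
where the minimum $e_p$ is less than $S_0+\epsilon$ for $p$ near $4$.

Choose $K$ containing the support of $\kappa$. By the Dirichlet principle, $\lim\phi_j$, extended by $\phi$ on $K$, is the unique element of least energy in $\mathcal D$ among those equal to $\phi$ on $K$. Hence $\phi$ is admissible. By H\"older's inequality,
$$
\int J^2=e_p^2\int\kappa^2\phi^{2p-4}dV_g\le e_p^2\Big(\int\kappa\,dV_g\Big)^{(4-p)/p}.
$$
We have $m(1)\ge0$ always, and $m(1)\ge3kS_0^2/4$ by (iv) if $S_0>0$. Insert these bounds into (\ref{total}), and let $p\to4$ and $\epsilon\to0$. We get $\int Q_g\,dV_g\le\frac34(2-k)S_0^2$, which is (\ref{main1}).
\end{proof}

\section{Proof of (\ref{main2}) -- Shape of an End}

In this section we determine the topology of the ends. From now on $S>0$ and $W_g\in L^2$. Since $k<\infty$, we may enlarge $K$ so that each component of $E$ has exactly one end. We fix an admissible $\phi$ and one component, which we again call $E$, and we restrict $\zeta$ to it. We shall often use that the $L^4$ norm of a one-form and the $L^2$ norms of a covariant two-tensor and of $W$ are conformally invariant.

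Given a positive $h$-harmonic function $H$ on $E$, put
$$
s=\tfrac12\log H,\qquad\omega=ds,\qquad\hat g=Hh,\qquad T=\hat\nabla\omega,
$$
and
$$
\Sigma_t=\{s=t\},\qquad D_t(r)=\{|s-t|\le r\},\qquad D_t=D_t(1).
$$
Unless stated otherwise, unmarked norms, operators and integrals now refer to $\hat g$. Let $A$ and $B$ be the Schouten tensors of the scalar-flat metrics $h=e^{-2s}\hat g$ and $H^2h=e^{2s}\hat g$. The transformation law of the Schouten tensor gives
\begin{equation}\label{sch}
T=\tfrac12(A-B),\qquad A_{\hat g}=\tfrac12(A+B)+\tfrac12|\omega|^2\hat g-\omega\otimes\omega .
\end{equation}
Taking traces, $\dv\omega=0$ and $J_{\hat g}=|\omega|^2$. Hence
\begin{equation}\label{sob2}
S\|\psi\|_4^2\le\int\big(|\nabla\psi|^2+|\omega|^2\psi^2\big)
\end{equation}
for $\psi$ with compact support in the interior of $E$. Write $\Rm_{\hat g}=\Rm_0+\Psi$, where $\Rm_0$ is the Kulkarni-Nomizu product of $\frac12|\omega|^2\hat g-\omega\otimes\omega$ with $\hat g$. This is the curvature tensor of a round cylinder with axis $\omega$, so its contraction with $\omega$ vanishes. Also $|\Psi|\lesssim|W|+|A|+|B|$.

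\begin{proposition}\label{p4}
There is an unbounded $h$-harmonic function $H\ge1$ on $E$, with $H=1$ on $\partial E$, such that:

{\rm(i)} $B,T,\Psi\in L^2$ and $\sup_t\int_{D_t}|\omega|^4<\infty$.

{\rm(ii)} $\int|\omega|^2|T|^2e^{-2s}<\infty$, the function $s$ is proper, and $\sup_t\vol(D_t)<\infty$.

{\rm(iii)} For some $t_0$, the form $\omega$ has no zero in $\{s\ge t_0\}$, and
$$
\int_{\{s\ge t_0\}}\Big(\frac{|T|^4}{|\omega|^4}+\frac{|\nabla T|^2}{|\omega|^2}\Big)<\infty .
$$

{\rm(iv)} $\{s\ge t_0\}$ is diffeomorphic to $\mathbb S^3/\Gamma\times[t_0,\infty)$. In the metric $g_*=|\omega|^2\hat g$, the area of $\Sigma_t$ tends to $I=2\pi^2/|\Gamma|$. Outside a set of values $t$ of finite measure, $(\Sigma_t,g_*)$ satisfies the $L^1$ and $L^2$ Poincar\'e inequalities with a fixed constant.
\end{proposition}

\begin{proof}
(i) In this part we compute in $h$. Suppose first that $H$ is bounded and harmonic near infinity. Let $\xi=\zeta'\rho_j$, where $\zeta'$ is like $\zeta$ but supported far out. Bochner's formula, $A\in L^2$ and Proposition \ref{p3} (i) give $\|\xi^2\nabla^2H\|_2\lesssim\|\xi\nabla H\|_4$. Therefore
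$$
\|\xi\nabla H\|_4^4=-\int H\dv\big(\xi^4|\nabla H|^2\nabla H\big)\lesssim\|\xi\nabla H\|_4^3 .
$$
Thus $\nabla H\in L^4$ and $\nabla^2H\in L^2$ near infinity. Note also that $\int\langle Z,\nabla\rho_j\rangle\to0$ for every vector field $Z$ which is in $L^{4/3}$ near infinity. Such a field produces no boundary term there.

Let $G_x$ be the minimal Dirichlet Green function of $E$, with pole $x$ far out. The preceding paragraph applies to $H_x=1+G_x$. So the flux of $G_x$ through $\partial E$ is $1$. By the Harnack inequality and the Hopf lemma, $H_x$ is locally bounded as $x\to\infty$. Along a sequence it converges locally smoothly to a harmonic function $H$ with flux $1$. This function is unbounded, since otherwise its flux would vanish.

Put $w=\log H_x$, and let $B_x$ be the Schouten tensor of $H_x^2h$. Equation (\ref{eq}), applied to this scalar-flat metric in place of $g$, reads
$$
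2|B_x|^2-2|A|^2=\dv Z,\qquad Z=\nabla|\nabla w|^2-4A\nabla w .
$$
Near infinity $Z\in L^{4/3}$. At distance $r$ from the pole, $G_x\sim(4\pi^2r^2)^{-1}$ together with its derivatives, so $Z=-8r^{-3}\partial_r+o(r^{-3})$. Testing with $\zeta$ gives
$$
2\int\zeta|B_x|^2=2\int\zeta|A|^2+16\pi^2-\int\langle Z,\nabla\zeta\rangle\lesssim1 .
$$
Next let $F=(1+\tau H_x)^{-1}$ and $z=1-F$. Then $\Delta F=2Fz^2|\nabla w|^2$, and $F=O(r^2)$ at the pole. Testing with $\zeta F$ gives
$$
\int\zeta F\big(2z^2|\nabla w|^4-4zA(\nabla w,\nabla w)\big)=2\int\zeta F\big(|B_x|^2-|A|^2\big)+O(1).
$$
So $\int\zeta Fz^2|\nabla w|^4\lesssim1$, uniformly in $x$ and $\tau$. Take $\tau=e^{-2t}$, let $x\to\infty$, and use Fatou's lemma and (\ref{sch}).

(ii) Write $q=|\omega|$. Bochner's formula in $\hat g$ and (\ref{sch}) give
$$
\tfrac12\Delta q^2=|T|^2+(A+B)(\omega,\omega),\qquad\langle\nabla q^2,\omega\rangle=(A-B)(\omega,\omega).
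$$
Since $\Delta_h=H(\Delta-2\langle\omega,\nabla\,\cdot\,\rangle)$, it follows that
\begin{equation}\label{boch}
\tfrac12\Delta_hq^2\ge H|T|^2-2|B|_hq^2 .
\end{equation}
By Kato's inequality, $-\Delta_hq\le2|B|_hq$ weakly. By (i), $q\in L^4(h)$ and $|B|_h,|\nabla q|_h\in L^2(h)$. The Brezis-Kato iteration \cite{BK} uses only (\ref{sob}) and test functions $\zeta^2q\min\{q,L\}^b$, which are allowed because $q\nabla q\in L^{4/3}(h)$. It gives $q\in L^p(h)$ for all finite $p$. Testing (\ref{boch}) with $\zeta\rho_jq^2$ now proves the first assertion.

It also follows that $\alpha(s)$ is a cutoff for every $\alpha\in C_c^\infty((0,\infty);[0,1])$. If $D_t$ is not compact and $t>3$, then Proposition \ref{p3} (iv) yields a cutoff supported in $D_t(3)$ with mass at least $3S^2/4$. The total mass is finite, so $D_t$ is compact for all large $t$. As $E$ has one end and $s$ is unbounded, $s$ tends to infinity along that end.

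Since $\dv\omega=0$, the flux $\beta=\int_{\Sigma_t}|\omega|\,d\sigma$ is a positive constant, and $\int_{D_t}|\omega|^2=2\beta$ for $t\ge1$. Applying (\ref{sob2}) to a function of $s$ bounds $\vol(D_t)$.

(iii) The curl and the divergence of $T=\nabla\omega$ are contractions of $\Rm_{\hat g}$ with $\omega$, so they are $O(|\Psi||\omega|)$. For a Lipschitz function $\xi$ of compact support in the interior of $E$, the Weitzenb\"ock formula gives
$$
\int|\nabla(\xi T)|^2\lesssim\int\Big(|\nabla\xi|^2|T|^2+\xi^2|\Psi|^2|\omega|^2+\xi^2(|\Psi|+|\omega|^2)|T|^2\Big).
$$
Suppose that $\xi$ is supported far out, where $\|\Psi\|_2$ is small, and that $|\omega|\le\delta$ on its support. Then (\ref{sob2}) absorbs the term with $|\Psi||T|^2$, and
\begin{equation}\label{basic}
\|\xi T\|_4^2+\int\xi^2|\nabla T|^2\lesssim\delta^2\int\xi^2\big(|\Psi|^2+|T|^2\big)+\int|\nabla\xi|^2|T|^2 .
\end{equation}

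{\it Step 1: smallness at every level of $|\omega|$.} Fix a large $t$, and put
$$
\epsilon=t^{-1}+\int_{\{s\ge t\}}\big(|\Psi|^2+|T|^2\big).
$$
For $i\in\mathbb Z$ let $\ell_i=\frac14\,2^{-|i|/t}$ and $L_i=\sum_{j\le i}\ell_j\le t$. Define
$$
N_i=D_{3t}(t+L_i)\cap\{|\omega|<2^i\},\quad b_i=4^{-i}\|T\|_{L^4(N_i)}^2,\quad e_i=4^{-i}\int_{N_i}|\omega|^2|T|^2 .
$$
Take for $\xi$ a function of $s$ times a function of $|\omega|$, equal to $1$ on $N_{i-1}$ and to $0$ off $N_i$, with $|\nabla\xi|\lesssim|\omega|/\ell_i+2^{-i}|T|$. Then (\ref{basic}) becomes
$$
b_{i-1}\lesssim\epsilon+\ell_i^{-2}e_i+b_i^2 .
$$
Always $e_i\le\epsilon$. If $i\ge0$, then $e_i\lesssim e^{10t}4^{-i}$ by (ii). If $i<0$ and $b_i\le1$, then $e_i\le4^ib_i\vol(N_i)^{1/2}\lesssim\sqrt t\,4^i$. In both cases
$$
e_i\lesssim\epsilon^{1-1/t}\big(e^{10t}4^{-|i|}\big)^{1/t}\lesssim\sqrt\epsilon\,\ell_i^2 .
$$
So $b_i\le1$ implies $b_{i-1}\le C_1(\sqrt\epsilon+b_i^2)$, with $C_1$ independent of $i$ and $t$. Since $D_{3t}(2t)$ is compact, $b_i\to0$ as $i\to+\infty$. For large $t$, downward induction gives $b_i\le2C_1\sqrt\epsilon$ for all $i$. Hence
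\begin{equation}\label{level}
\lim_{t\to\infty}\ \sup_{\delta>0}\ \delta^{-4}\int_{D_t\cap\{|\omega|<\delta\}}|T|^4=0 .
\end{equation}

{\it Step 2: absence of zeros.} Suppose $\omega(x)=0$ and $s(x)=t$. By unique continuation, the leading term of $s-t$ in normal coordinates at $x$ is a nonzero homogeneous polynomial $P$ of degree $d+1\ge2$. Rescale by $\delta^{1/d}$, and use Fatou's lemma and $|\nabla^2P(y)|\ge d|\nabla P(y)|/|y|$. We get
$$
\liminf_{\delta\to0}\delta^{-4}\int_{D_t\cap\{|\omega|<\delta\}}|T|^4\ge\int_{\{|\nabla P|<1\}}|\nabla^2P|^4dy\ge\frac{\pi^2d^3}2 .
$$
By (\ref{level}) this cannot happen for large $t$.

{\it Step 3: summation.} On the cell $\{j\le s<j+1,\ 2^i\le|\omega|<2^{i+1}\}$, let $b_{ij}^2$, $c_{ij}$ and $\epsilon_{ij}$ be the integrals of $|T|^4/|\omega|^4$, $|\nabla T|^2/|\omega|^2$ and $|\Psi|^2+|T|^2$. By (\ref{basic}),
$$
b_{ij}+c_{ij}\lesssim\sum_{|i'-i|\le1,\ |j'-j|\le1}\big(\epsilon_{i'j'}+b_{i'j'}^2\big),
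$$
and $\sup_ib_{ij}\to0$ by (\ref{level}). Multiply by $\kappa^{|i|+j}$, where $1/2<\kappa<1$, and sum over all $i$ and all $j>j_0$. For large $j_0$ the quadratic terms are absorbed, except for those in the row $j=j_0$. That row has finitely many nonempty cells by Step 2. Letting $\kappa\to1$ gives $\sum_{j>j_0}\sum_i(b_{ij}+c_{ij})<\infty$, which proves (iii).

(iv) By (ii) and (iii), $\{s\ge t_0\}$ is diffeomorphic to $\Sigma_{t_0}\times[t_0,\infty)$. The level sets are connected because $E$ has one end. Let $\lambda=\log|\omega|$, so that $g_*=e^{2\lambda}\hat g$ and $|ds|_{g_*}=1$. By (iii), $\nabla\lambda\in L^4$ and $\nabla^2\lambda\in L^2$ on $\{s\ge t_0\}$. The second fundamental form $\II$ of the level sets in $g_*$ satisfies $|\II|_{g_*}\lesssim|T|/|\omega|^2$. With (\ref{sch}) we obtain
\begin{equation}\label{II}
A_{g_*}-\tfrac12g_*+\omega\otimes\omega\in L^2(g_*),\qquad\II\in L^2(g_*)\cap L^4(g_*).
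\end{equation}
Let $\epsilon(t)$ be the squared $L^2$ distance from the curvature tensor of $(\Sigma_t,g_*)$ to the tensor of constant curvature one. The Gauss equation and (\ref{II}) give $\int^\infty\epsilon(t)\,dt<\infty$.

Let $I(t)$ be the $g_*$-area of $\Sigma_t$. The integral $\int_{t-1}^{t+1}I(r)\,dr=\int_{D_t}|\omega|^4$ is bounded above by (i), and is at least $4\beta^2/\vol(D_t)$. By (\ref{II}) the variation of $I(\cdot)$ on $[t-1,t+1]$ tends to $0$. So $I(t)$ stays between two positive constants.

We now use two known results on closed connected three-manifolds. By Aubry \cite{Au}, if the mean square of $(2-\Ric_{\min})_+$ is small enough, then the diameter is at most $2\pi$. By Petersen and Wei \cite{PW}, a class with volume bounded below, diameter and $\|\Rm\|_2$ bounded above, and $\|(\Ric_{\min})_-\|_2$ small enough is precompact in $C^\gamma$, $\gamma<1/2$, with $W^{2,2}$ bounds in harmonic coordinates. Thus every sequence $(\Sigma_{t_j},g_*)$ with $\epsilon(t_j)\to0$ has a subsequence converging in $C^0$, up to diffeomorphisms, to a space form of curvature one. The order of its fundamental group is that of $\pi_1(\Sigma_{t_0})$, so its volume is a fixed number $I$. The Poincar\'e inequalities follow whenever $\epsilon(t)$ is small, and $I(t)\to I$ by the variation bound.
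\end{proof}

\section{Proof of (\ref{main2}) -- Isoperimetric Ratio of an End}

In this section we express the isoperimetric ratio of $E$ through the number
$$
a=\frac{m(\zeta)}{4I}=\frac{|\Gamma|\,m(\zeta)}{8\pi^2}.
$$
We keep the notation of Section 4. Boundedness and convergence in $L^p$ or in measure always refer to the slabs $D_t$ as $t\to\infty$. Call a locally Lipschitz function $\psi$ \emph{tame} if for each $\epsilon>0$ there is $C_\epsilon$ such that, for all large $t$ and all measurable $O\subset D_t(2)$,
$$
\int_O|\nabla\psi|^2\le\epsilon\vol(O)^{1/2}+C_\epsilon\vol(O).
$$
The gradient of a tame function is bounded in weak $L^4$, hence in $L^3$.

\begin{proposition}\label{p5}
If $H$ is multiplied by a suitable positive constant, then:

{\rm(i)} $\beta=I$, and $|\omega|^{\pm1}\to1$ in every $L^p$, $p<\infty$. For each tame $\psi$ there are constants $c_t$ such that $e^{|\psi-c_t|}$ is bounded in every such $L^p$ and
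\begin{equation}\label{poin}
\int_{D_t}(\psi-c_t)^2|\omega|^2\lesssim\int_{D_t(2)}|\nabla\psi|^2+o(1).
\end{equation}

{\rm(ii)} $y=v/H$ tends to $2a$ in $L^{3/2}$, and $U=u-as$ is tame.

{\rm(iii)} $\nabla U\to0$ in $L^2$, and $1\le a\le2$.

{\rm(iv)} The isoperimetric ratio $\mu$ of $E$ exists and equals $(a-1)|\Gamma|^{-1/3}$.

{\rm(v)} (\ref{main2}) holds.
\end{proposition}

\begin{proof}
(i) We begin with a Poincar\'e inequality in $g_*$. For $p\in\{1,2\}$ and locally Lipschitz $\psi$, there are constants $c_t$ such that for all $L>0$
\begin{equation}\label{poin0}
\int_{D_t(2)}\min\{|\psi-c_t|,L\}^p\,dV_{g_*}\lesssim\int_{D_t(2)}|d\psi|_{g_*}^p\,dV_{g_*}+o(1)L^p .
\end{equation}
Indeed, by Proposition \ref{p4} (iv) some level set in $D_t(2)$ satisfies the Poincar\'e inequality and carries no more $p$-energy than the slab. Let $c_t$ be the mean of $\psi$ on it. Put $F=\min\{|\psi-c_t|,L\}$ and $\Phi(r)=\int_{\Sigma_r}F^pd\sigma_{g_*}$. Then
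$$
|\Phi'(r)|\lesssim\int_{\Sigma_r}\big(F^{p-1}|d\psi|_{g_*}+L^p|\II|_{g_*}\big)\,d\sigma_{g_*}.
$$
Integrating from the chosen level set, and using (\ref{II}) and Young's inequality, bounds $\sup\Phi$ by the right side of (\ref{poin0}).

Next let $\gamma$ be $g_*$ or $\hat g$. Since $J_{g_*}-1\in L^2(g_*)$, inequality (\ref{sob2}) holds far out in both metrics, with $S/2$ in place of $S$. Suppose that, with respect to $\gamma$, the function $\psi$ is tame, $|\omega|$ is bounded in $L^8$, and
\begin{equation}\label{tight}
\lim_{L\to\infty}\limsup_{t\to\infty}\vol_\gamma\big(D_t(2)\cap\{|\psi-c_t|>L\}\big)=0 .
\end{equation}
Let $V_j$ be the $\gamma$-volume of $D_t(1+2^{-j})\cap\{|\psi-c_t|>L+j\}$. Apply (\ref{sob2}) to $\min\{1,(|\psi-c_t|-L-j)_+\}$ times a function of $s$. We get
$$
V_{j+1}^{1/2}\lesssim\epsilon V_j^{1/2}+C'_\epsilon4^jV_j^{3/4}.
$$
Given $0<\kappa<4^{-4}$, choose $\epsilon$ small and then $L$ large. Induction gives $V_j\le\kappa^jV_0$ for large $t$. So $e^{|\psi-c_t|}$ is bounded in every $L^p(\gamma)$.

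Apply this to $\gamma=g_*$ and $\psi=\lambda$, which is tame because $d\lambda\in L^4$. By (\ref{poin0}), $\lambda-c_t\to0$ in measure. Hence $e^{\pm(\lambda-c_t)}\to1$ in every $L^p(g_*)$. Now
$$
2\beta=\int_{D_t}e^{-2\lambda}dV_{g_*}=e^{-2c_t}(2I+o(1)).
$$
Multiplying $H$ by a constant multiplies $\beta$ by that constant, shifts $s$, and leaves $g_*$ unchanged. We arrange that $\beta=I$. Then $c_t\to0$, which proves the first assertion.

Finally let $\psi$ be tame for $\hat g$. The $g_*$-energy of $\psi$ on $D_t(2)$ is $\int_{D_t(2)}|\nabla\psi|^2|\omega|^2=\int_{D_t(2)}|\nabla\psi|^2+o(1)$, which is bounded. So (\ref{poin0}) gives (\ref{tight}), first for $g_*$ and then for $\hat g$. The exponential bounds follow. They allow us to remove the truncation and change the weight in (\ref{poin0}), which gives (\ref{poin}).

(ii) In the metric $\hat g$, equation (\ref{eq}) reads
\begin{equation}\label{eqy}
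-\dv\big(\nabla y+2y\omega-\hat X\big)=\hat f,\qquad\hat f=H^{-2}f\in L^1,\qquad|\hat X|\le4|A|\sqrt y,
\end{equation}
where $\hat X=H^{-2}X$. The estimates of Proposition \ref{p3} (i) show that $y$ is bounded in weak $L^2$ and $\nabla y+2y\omega$ is bounded in weak $L^{4/3}$. So $\nabla y$ is bounded in $L^p$ for $p<4/3$, and $\hat X\to0$ in $L^{5/4}$.

Test (\ref{eqy}) with $\xi(s)^2(1+y)^{-2}$, where $\xi$ is $1$-Lipschitz, equals $1$ on $[t_1+1,t]$ and vanishes off $[t_1,t+1]$, and $t_1$ is fixed and large. The terms with $\xi'$ are bounded uniformly in $t$. So is the term $\int\xi^2\langle\omega,\nabla(1+y)^{-1}\rangle$, because $\dv\omega=0$. Absorbing the term with $\hat X$, we obtain
$$
\int_{\{s\ge t_1+1\}}\frac{|\nabla y|^2}{(1+y)^3}<\infty .
$$
Hence $\nabla y\to0$ in measure, and so in $L^{5/4}$. By (\ref{poin0}) with $p=1$ there are constants $y_t$, necessarily bounded, with $y-y_t\to0$ in measure, and so in $L^{3/2}$. Let $\alpha(s)$ rise linearly from $0$ to $1$ across $D_t$ and stay equal to $1$ beyond it. Then
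$$
m(\zeta)=m(\alpha(s))=\frac12\int_{D_t}\langle\nabla y+2y\omega-\hat X,\omega\rangle-\int\alpha(s)\hat f=2Iy_t+o(1).
$$
Thus $y_t\to2a$.

Now let $\xi=\xi(s)$ equal $1$ on $D_t(2)$ and vanish off $D_t(3)$. Testing (\ref{eqy}) with $\xi^2\min\{y/\tau,1\}$ gives, uniformly in $\tau>0$,
$$
\frac1\tau\int_{\{y<\tau\}}\xi^2|\nabla y|^2\lesssim\int_{D_t(3)}\Big(|\hat f|+|A|^2+|\omega|\big(|\nabla y|+|\hat X|\big)\Big)=o(1).
$$
Apply (\ref{sob2}) to $\xi(\min\{y,\tau\}-\tau/2)_+$, and use the bounds for $\omega$ in $L^8$ and for $y$ in weak $L^2$. We get
$$
\tau\vol\big(D_t(2)\cap\{y>\tau\}\big)^{1/2}\lesssim o(1)+\tau^{-1/2}.
$$
So the left side is at most $\epsilon$ for $\tau\ge\tau_\epsilon$ and large $t$. The layer-cake formula then gives $\int_Oy\le2\epsilon\vol(O)^{1/2}+\tau_\epsilon\vol(O)$. Since $|\nabla u|^2\le y$ and $\int_O|\omega|^2\lesssim\vol(O)^{3/4}$, the function $U$ is tame.

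(iii) The equation $-\Delta_hu=v$ becomes
\begin{equation}\label{eqU}
-\Delta U+2\langle\omega,\nabla U\rangle=\varrho:=y-2a|\omega|^2,
\end{equation}
and $\varrho\to0$ in $L^{3/2}$. The mean $\bar U(r)=I^{-1}\int_{\Sigma_r}U|\omega|\,d\sigma$ satisfies
$$
-\bar U''+2\bar U'=\bar\varrho:=I^{-1}\int_{\Sigma_r}\frac\varrho{|\omega|}\,d\sigma .
$$
On unit intervals, $\bar\varrho\to0$ in $L^1$ and $\bar U'$ is bounded in $L^1$. Hence
$$
\bar U'(r)=\int_r^\infty e^{2(r-r')}\bar\varrho(r')\,dr'\to0 .
$$
Put $\tilde U=U-\bar U(s)$. By (i) it is bounded in every $L^p$. Since the mean minimizes the quadratic deviation on each level set, (\ref{poin}) gives $\int_{D_t}\tilde U^2|\omega|^2\lesssim\int_{D_t(2)}|\nabla U|^2+o(1)$.

Test (\ref{eqU}) with $\xi(s)\tilde U$, where $\xi$ is $e^{-\epsilon|s-t|}$ times a fixed function vanishing for $s\le t_1$ and equal to $1$ for $s\ge t_1+1$. As $\tilde U$ has mean zero on each level set, we find
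$$
\int\xi|\nabla U|^2=\int\xi'\big(\tilde U^2|\omega|^2-\tilde U\langle\omega,\nabla U\rangle\big)+\int\xi\big(\tilde U\varrho+\bar U'\langle\omega,\nabla U\rangle\big).
$$
For fixed $\epsilon\le1$ the last integral tends to $0$ as $t\to\infty$. The preceding one is at most $C\epsilon\int\xi|\nabla U|^2+o(1)$, with $C$ independent of $\epsilon$. Taking $\epsilon$ small shows that $\nabla U\to0$ in $L^2$.

By (i), the constants $c_t$ attached to $U$ now satisfy $e^{U-c_t}\to1$ in every $L^p$. Overlapping slabs give $c_{t+1}-c_t\to0$, so $c_j=o(j)$ along the integers. If $a<1$, choose $p>4$ with $pa<4$. Then
$$
\int_Ee^{pu}dV_h=\int_Ee^{pU+(pa-4)s}<\infty,
$$
contrary to Proposition \ref{p3} (ii). So $a\ge1$. Passing to the limit in $|\nabla u|^2\le y$ gives $a^2\le2a$.

(iv) We have $g=e^{2w}g_*$ with $w=(a-1)s+U-\lambda$. Put $F=U-\lambda-c_t$ and fix $p\in\{3,4\}$. The function $r\mapsto\int_{\Sigma_r}e^{pF}d\sigma_{g_*}$ has average $I+o(1)$ on $[t-1,t+1]$. Its variation there is at most a constant times
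$$
\int_{D_t}e^{pF}\big(|dF|_{g_*}+|\II|_{g_*}\big)\,dV_{g_*}=o(1).
$$
Therefore, uniformly for $|r-t|\le1$,
$$
Z_p(r):=\int_{\Sigma_r}e^{pw}d\sigma_{g_*}=(I+o(1))\,e^{p((a-1)r+c_t)} .
$$
Here $Z_3(t)=\area_g(\Sigma_t)$, and $Z_4(t)$ is the derivative of $\vol_g\{s\le t\}$. It follows that $Z_3^{4/3}/Z_4\to I^{1/3}$, and that $Z_4(t-r)/Z_4(t)\to e^{-4(a-1)r}$ locally uniformly in $r$.

{\it Case 1: $a>1$.} Then $Z_4(t)\to\infty$. Iterating over unit steps bounds the last quotient by $Ce^{-2(a-1)r}$ as long as $t-r$ is large. By dominated convergence, $\vol_g\{s\le t\}/Z_4(t)\to1/(4(a-1))$.

{\it Case 2: $a=1$.} By Fatou's lemma, $\vol_g\{s\le t\}/Z_4(t)\to\infty$.

In both cases $\mu=(a-1)\big(I/(2\pi^2)\big)^{1/3}=(a-1)|\Gamma|^{-1/3}$.

(v) Cut each end along a far level set. By Proposition \ref{p4} (iv) we obtain a compact manifold $N$ whose interior is diffeomorphic to $M$. Chern's formula \cite{Ch} for $(N,h)$ is
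\begin{align*}
\chi(M)={}&\frac1{8\pi^2}\int_N\Big(\frac14|W_h|_h^2+\frac32J_h^2-2|A_h^\circ|_h^2\Big)dV_h\\
&+\int_{\partial N}\Big(\frac{\det\mathcal L}{2\pi^2}+O\big(|\Rm_h|_h|\mathcal L|\big)\Big)d\sigma_h,
\end{align*}
where $\mathcal L$ is the shape operator, normalized to be the identity for the Euclidean unit ball. On an end, $h=e^{-2(s+\lambda)}g_*$. If $\nu$ is the $g_*$-gradient of $s$, then
$$
\mathcal L=e^{s+\lambda}\big(\II-(1+\partial_\nu\lambda)\,\mathrm{Id}\big).
$$
We know that $\II$ and $d\lambda$ lie in $L^4(g_*)$. Since $\Rm_h\in L^2(h)$, the function $e^{-2(s+\lambda)}|\Rm_h|_h$ lies in $L^2(g_*)$. Choose levels $t_j\to\infty$ on which the corresponding three norms tend to $0$. The boundary term of this end then tends to $-I/(2\pi^2)=-1/|\Gamma|$.

Let $a_i$ be the number $a$ of the $i$-th end, so that $m(1)=\sum_i8\pi^2a_i/|\Gamma_i|$. By (\ref{total}) and (iv),
$$
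\chi(M)-\frac1{32\pi^2}\int_M\big(|W_g|^2+4Q_g\big)\,dV_g=\sum_{i=1}^k\frac{a_i-1}{|\Gamma_i|}=\sum_{i=1}^k\frac{\mu_i}{|\Gamma_i|^{2/3}} .
$$
Finally $e^{2s}=(\phi H)/\phi$, and both $\phi H$ and $\phi$ solve the conformal Laplace equation of $g$ on $E$. This completes the proof of Theorem \ref{t1}.
\end{proof}

\end{document}
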